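\documentclass[a4paper,oneside,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Aut}{{\rm Aut}}
\newcommand{\SAut}{{\rm SAut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Inn}{{\rm Inn}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\Gamma}
\newcommand{\w}{\omega}

\title{Cocycle rigidity and entropy for $\Aut(F_n)$}
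\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for $n\ge 66$, in every bounded linear cocycle over a probability measure preserving action of $\Aut(F_n)$, the inner automorphisms act through a compact extension of a unipotent group. This is a cocycle version of the Formanek--Zelmanov--Lubotzky conjecture, and it yields cocycle superrigidity whenever the inner automorphisms act ergodically. It follows that in a smooth volume preserving action on a closed manifold of any dimension, the entropy of an automorphism depends only on its outer class. For large $n$, the entropy vanishes in all such actions if and only if that class has polynomial growth.
\end{abstract}

\section{Introduction}

Much of the study of $\Aut(F_n)$ and $\Out(F_n)$ is guided by a comparison with lattices in Lie groups of higher rank. Rigidity for those lattices comes in three stages. Mostow's theorem concerns isomorphisms, Margulis's concerns linear representations, and Zimmer's \cite{Zim} concerns linear cocycles over measure preserving actions. The last of these gives access to smooth dynamics, since the derivative of an action is such a cocycle.

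For automorphism groups of free groups, the first stage is well understood: the abstract commensurators were determined by Farb and Handel \cite{FH}, Horbez and Wade \cite{HW}, and Bridson and Wade \cite{BW2}. The last two papers rest on direct products of free groups, and Bridson and Wade \cite{BW} classified the products with the largest possible number of factors. The same subgroups govern the second stage. Formanek and Procesi \cite{FP} used a copy of $F_2\times F_2$ to prove that $\Aut(F_n)$ is not linear for $n\ge3$. Their argument led to the conjecture, due to Formanek--Zelmanov and Lubotzky, that $\Inn(F_n)$ has virtually solvable image in every linear representation of $\Aut(F_n)$. Hanany \cite{Han2} has recently proved this over $\C$, showing that the image is in fact virtually unipotent.

This article takes up the third stage. To see what one should expect, let $K$ be a compact connected semisimple Lie group and consider the volume preserving action of $\Aut(F_n)$ on $\Hom(F_n,K)=K^n$. The inner automorphism $\ad_w$ conjugates each homomorphism by its value at $w$. Thus it moves each $K$-orbit isometrically, and acts trivially on the space of orbits. We shall prove that, infinitesimally, every action looks like this one.

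A cocycle $\alpha\colon\G\times\Omega\to\GL_d(\R)$ is \emph{bounded} if $\alpha(g,\cdot)^{\pm1}$ is essentially bounded for each $g\in\G$. In the first three theorems, \emph{$n\ge66$, the subgroup $\G<\Aut(F_n)$ has finite index, and $N=\G\cap\Inn(F_n)$}.

\begin{thmA}\label{t:A}
Suppose that $\G$ acts ergodically on a standard probability space $\Omega$, preserving the measure. Every bounded cocycle $\G\times\Omega\to\GL_d(\R)$ is cohomologous to a block upper triangular cocycle whose diagonal blocks are orthogonal on $N\times\Omega$.
\end{thmA}

There is no restriction on $d$ or on the action. When the target is simple, the conclusion takes the form of Zimmer's theorem. Recall that a cocycle with values in a real algebraic group $H$ is \emph{Zariski dense} if it is not cohomologous to a cocycle with values in a proper algebraic subgroup.

\begin{thmA}\label{t:B}
Let $\Omega$ be as in Theorem~\ref{t:A}, and let $H$ be the group of real points of a connected, adjoint, $\R$-simple algebraic group. Assume that $H$ is not compact. Every bounded Zariski dense cocycle $\G\times\Omega\to H$ is cohomologous to the lift of a cocycle for the action of $\G/N<\Out(F_n)$ on the space of $N$-ergodic components. In particular, if $N$ acts ergodically, then the cocycle is cohomologous to a homomorphism $\G\to\G/N\to H$.
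\end{thmA}

When a group is generated by a chain of commuting amenable subgroups, each of which acts ergodically, the method of Bader and Furman \cite{BF} leads to superrigidity. Theorem~\ref{t:B} makes no such assumption, and it has content for actions such as the one on $K^n$, where $N$ is far from ergodic.

We turn to smooth dynamics. Property (T) is known to obstruct actions on manifolds of small dimension (see \cite{LM} for recent progress), but $\Aut(F_n)$ has many actions in large dimensions. The next two theorems apply to all of them.

\begin{thmA}\label{t:C}
Suppose that $\G$ acts by $C^1$ diffeomorphisms on a closed manifold, preserving a Borel probability measure $m$. If $\phi,\psi\in\G$ have the same image in $\Out(F_n)$, then they have the same Lyapunov exponents almost everywhere. In particular, inner automorphisms have zero entropy. If the action is $C^2$ and $m$ is a smooth volume, then $h_m(\phi)=h_m(\psi)$.
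\end{thmA}

\begin{thmA}\label{t:D}
There is an integer $n_1$ such that for $n\ge n_1$ and $\phi\in\Aut(F_n)$ the following are equivalent.
\begin{enumerate}
\item The outer class of $\phi$ has polynomial growth.
\item In every bounded linear cocycle over a probability measure preserving action of $\Aut(F_n)$, all Lyapunov exponents of $\phi$ vanish.
\item In every smooth volume preserving action of $\Aut(F_n)$ on a closed manifold, $\phi$ has zero metric entropy.
\end{enumerate}
\end{thmA}

The implication from (1) to (2) extends at once to finite-index subgroups of $\Aut(F_n)$ and $\Out(F_n)$; see Section~\ref{s:metrics}.

These results fall short of a complete analogue of Zimmer's theorem, because they do not classify the cocycles of $\Out(F_n)$. We also expect the bound $n\ge66$ to be far from optimal. It comes from Section~\ref{s:products} alone.

\subsection*{Techniques and proofs}

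A bounded cocycle defines an isometric action on the CAT(0) space $X$ of measurable inner products on $\Omega\times\R^d$. Our main task is to prove that $\Inn(F_n)$ has almost fixed points in $X$ (Theorem~\ref{t:almost}). We do this first for free factors of rank two and then pass to the whole group.

Section~\ref{s:products} concerns the direct products of free groups that are formed by transvections. Their diagonal subgroups are conjugate to the individual factors. This kind of relation was exploited by Formanek and Procesi \cite{FP}, Gersten \cite{Ger} and Bridson \cite{Bri}. We need a quantitative consequence of it, which we obtain by an averaging argument similar in spirit to the proof of sharp metric cotype for CAT(0) spaces \cite{EMN}. Section~\ref{s:normal} converts such growth estimates into invariant flags and inner products.

The passage from rank two to rank $n$ occupies Section~\ref{s:energy}. Following Hanany \cite{Han2}, we regard $F_n$ as the fundamental group of a punctured sphere and allow one puncture to move. His proof then appeals to theorems of Mochizuki and to the Shafarevich morphism, neither of which is available for cocycles. We use instead the infimum of the energy of equivariant maps to $X$. We show that this is a subharmonic function of the moving puncture, and that it tends to zero when two punctures collide. The maximum principle then forces it to vanish.

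Toledo \cite{Tol} proved plurisubharmonicity of energy for closed surfaces and finite-dimensional targets, and Corlette and Zimmer \cite{CZ} used harmonic maps to study cocycles of lattices. In our setting the energy need not have a minimiser. We avoid this difficulty by applying the formula of Siu and Sampson \cite{Siu,Sam} to maps that are harmonic only along certain holomorphic discs.

Theorems~\ref{t:A}, \ref{t:B} and \ref{t:C} are deduced in Section~\ref{s:main}, and Theorem~\ref{t:D} in Section~\ref{s:poly}.

\section{Cocycles, inner products, and barycentres}\label{s:prelim}

Throughout, $(\Omega,m)$ is a standard probability space, groups acting on it are countable and preserve $m$, maps defined on it are measurable, and identities hold almost everywhere.

\subsection{The space of inner products}\label{s:metrics}

Let $P=\GL_d(\R)/{\rm O}(d)$ be the space of inner products on $\R^d$, and let $o$ be the standard one. We identify $T_oP$ with the symmetric matrices, with the inner product ${\rm tr}(AB)$. Then $P$ is a Hadamard manifold with curvature tensor $\mathsf R(A,B)C=-[[A,B],C]$. The distance $d(o,go)$ is the Euclidean norm of the vector of logarithms of the singular values $s_i(g)$.

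Let $X$ be the set of maps $\xi\colon\Omega\to P$ with $\int d(o,\xi)^2\,dm<\infty$. The $L^2$ distance, again denoted $d$, makes $X$ a CAT(0) space. Let $\xi_0$ be the constant map with value $o$. A bounded cocycle $\alpha\colon G\times\Omega\to\GL_d(\R)$ defines an isometric action of $G$ on $X$ by
\[ (g\xi)(g\w)=\alpha(g,\w)\xi(\w), \]
and we write $\|g\|=d(\xi_0,g\xi_0)$. The \emph{Lyapunov exponents} of $g$ are
\[ \lambda_i(g,\w)=\lim_{k\to\infty}\tfrac1k\log s_i(\alpha(g^k,\w)). \]
They all vanish if and only if $\|g^k\|=o(k)$.

Let $N<G$ be finitely generated. It has \emph{almost fixed points} if there are points of $X$ at which the displacements of its generators are arbitrarily small. Consider a symmetric probability measure on $N$ whose support is finite, contains $1$, and generates $N$, and let $w_t$ be the associated random walk. We say that $N$ has \emph{zero drift} if $\E\|w_t\|=o(t)$ for some such measure. Almost fixed points imply zero drift. Since $\E\|w_t\|$ is subadditive, zero drift passes to almost every ergodic component of any subgroup containing $N$.

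If $\G<G$ has finite index, then a bounded cocycle for $\G$ on $\Omega$ induces a bounded cocycle for $G$ on $(G\times\Omega)/\G$. This space contains a $\G$-invariant copy of $\Omega$, of positive measure, on which we recover the original cocycle. So statements about almost fixed points and vanishing of exponents pass from $G$ to $\G$.

\subsection{Barycentres}

The \emph{barycentre} of finitely many points $q_i\in P$, with weights $t_i\geq0$ of sum $1$, is the unique point $q$ such that $\sum t_i\log_qq_i=0$. It minimises $\frac12\sum t_id(\cdot,q_i)^2$, a function whose Hessian is at least the identity. Hence for every $p\in P$,
\begin{equation}\label{e:bary}
d(p,q)\le\Big|\sum t_i\log_pq_i\Big|,\qquad d(p,q)^2+\sum t_id(q,q_i)^2\le\sum t_id(p,q_i)^2.
\end{equation}
Barycentres in $X$ are taken pointwise, and satisfy the same inequalities, with $\log_p$ taking values in the Hilbert space of $L^2$ tangent vectors.

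\begin{lemma}\label{l:bary}
Let $u_i$ be smooth maps from a manifold to $P$, and let $(t_i)$ be a smooth, locally finite partition of unity. The barycentre $u$ of the $u_i$ with weights $t_i$ is smooth, and for every tangent vector $v$,
\[ |du(v)|\le\sum t_i|du_i(v)|+\sum|dt_i(v)|\,d(u,u_i). \]
\end{lemma}

\begin{proof}
Apply the implicit function theorem to $\sum t_i\log_uu_i=0$ and differentiate this equation. Use the lower bound on the Hessian, and the fact that $q\mapsto\log_pq$ is $1$-Lipschitz.
\end{proof}

\section{Direct products of free groups and growth}\label{s:products}

In this section $G=\Aut(F_n)$, with $n\ge66$, and we fix a bounded cocycle for $G$. Let
\[ F_n=A*\langle y_1,\dots,y_r\rangle. \]
For $w\in A$, let $\rho_i(w)$ be the automorphism that sends $y_i$ to $y_iw$ and fixes $A$ and the other $y_l$. The groups $\rho_i(A)$ generate a direct product $A^r$. We write $|w|=\|\rho_1(w)\|$.

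For a nonempty set of indices $I$, put $\rho_I(w)=\prod_{i\in I}\rho_i(w)$. If $i,l\in I$, then $\rho_I(w)$ fixes $y_ly_i^{-1}$. So $\rho_I(w)$ is conjugate to $\rho_1(w)$, by an automorphism that does not depend on $w$. Moreover $\ad_w=\ad_{y_1}^{-1}\rho_1(w)\,\ad_{y_1}\rho_1(w)^{-1}$. Hence there is a constant $C$ such that
\begin{equation}\label{e:conj}
\big|\,\|\rho_I(w)\|-|w|\,\big|\le C\quad\text{and}\quad\|\ad_w\|\le2|w|+C
\end{equation}
for all $w\in A$ and all nonempty $I$.

\begin{lemma}\label{l:average}
Let $w_0=1$ and $w_1,\dots,w_k\in A$. Let $l_1,\dots,l_r$ be independent and uniformly distributed in $\{0,\dots,k\}$, and put $T=\prod_i\rho_i(w_{l_i})$. There are an index $i$ and points $p,q\in X$ such that the numbers $D=d(\xi_0,p)$ and $\delta_l=d(p,\rho_i(w_l)q)$ satisfy
\[ D^2+\frac r{k+1}\sum_{l=0}^k\delta_l^2\le\E\|T\|^2. \]
\end{lemma}

\begin{proof}
Let $p$ be the barycentre of the random point $T\xi_0$, and let $v=\log_pT\xi_0$. Then $\E v=0$, and $D^2+\E|v|^2\le\E\|T\|^2$ by \eqref{e:bary}. The conditional expectations $\E(v\mid l_i)$ are the projections of $v$ to mutually orthogonal subspaces. So there is an $i$ with
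\[ \E\,|\E(v\mid l_i)|^2\le\E|v|^2/r. \]
Let $q$ be the barycentre of $T\xi_0$ conditioned on $l_i=0$. As the factors commute, the barycentre conditioned on $l_i=l$ is $\rho_i(w_l)q$. By \eqref{e:bary}, its distance from $p$ is at most $|\E(v\mid l_i=l)|$.
\end{proof}

The first application provides the decay that we shall need in the cusps of a punctured sphere.

\begin{proposition}\label{p:cyclic}
If $A=\langle a\rangle$, then $|a^k|=O(k^\theta)$ for some $\theta<1/2$.
\end{proposition}

\begin{proof}
Here $r\ge65$. Apply Lemma~\ref{l:average} to the two elements $w_0=1$ and $w_1=a^k$. By \eqref{e:conj} we have $\|T\|\le|a^k|+C$. Put $g=\rho_i(a^k)$. Following the chain of points $\xi_0,gq,g^2q,\dots,g^8q,g^8\xi_0$, and then using the Cauchy--Schwarz inequality, we obtain
\[ \|g^8\|\le2D+8(\delta_0+\delta_1)\le(4+256/r)^{1/2}\,(|a^k|+C). \]
Thus $|a^{8k}|\le c\,(|a^k|+C)+C$, where $1<c<\sqrt8$. It follows that $|a^{8^j}|=O(c^j)$. Writing $k$ in base $8$ gives the result, with $\theta=\log c/\log8$.
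\end{proof}

\begin{proposition}\label{p:drift}
If $A$ has rank $6$, then $\rho_1(A)$ and $\ad(A)$ have zero drift.
\end{proposition}

\begin{proof}
Here $r\ge60$. Fix a symmetric random walk on $A$ as in Section~\ref{s:metrics}, and let $f(t)^2$ be the expectation of $|w|^2$ at time $t$. The function $f$ is subadditive, and by \eqref{e:conj} it suffices to prove that $f(t)=o(t)$.

Let $w_1,\dots,w_{10}$ be independent samples of the walk at time $t$, and apply Lemma~\ref{l:average}. The element $W=w_1^{-1}w_2\,w_3^{-1}w_4\cdots w_9^{-1}w_{10}$ is a sample at time $10t$. As $\rho_i(w_l^{-1}w_{l+1})$ moves $q$ by at most $\delta_l+\delta_{l+1}$, we have
\[ \|\rho_i(W)\|^2\le\Big(2D+2\delta_0+\sum_{l=1}^{10}\delta_l\Big)^2\le\Big(4+\frac{154}r\Big)\E\|T\|^2\le7\,\E\|T\|^2, \]
where the expectation is over the labels $l_1,\dots,l_r$.

For commuting isometries $g$ and $h$, the CAT(0) quadrilateral inequality gives
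\[ \|gh\|^2+\|gh^{-1}\|^2\le2\|g\|^2+2\|h\|^2. \]
Once the labels are fixed, $T$ is a product of ten commuting, independent, symmetrically distributed elements $\rho_{I_l}(w_l)$, where the $I_l$ are disjoint and possibly empty. So the expectation of $\|T\|^2$ over the $w_l$ is at most $10(f(t)+C)^2$. Therefore
\[ f(10t)\le\sqrt{70}\,(f(t)+C)+C, \]
and $\sqrt{70}<10$.
\end{proof}

\section{Normal subgroups with zero drift}\label{s:normal}

This section contains the ergodic theory that we need. The first lemma is a case of Ledrappier's invariance principle \cite{Led}; we include the short proof.

\begin{lemma}\label{l:ledrappier}
If $N$ has zero drift for a bounded cocycle $\alpha$, then there are probability measures $\nu_\w$ on $\PP(\R^d)$ with $\alpha(g,\w)\nu_\w=\nu_{g\w}$ for all $g\in N$.
\end{lemma}

\begin{proof}
The group $N$ acts on $\Omega\times\PP(\R^d)$. Let $\nu_0$ be the product of $m$ with the round measure, and let $\nu_t=\E(w_t\nu_0)$. Write $\Ent$ for relative entropy, and put $J_t=\E\,\Ent(w_t\nu_0\,\|\,\nu_t)$. Then
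\[ J_t\le\E\,\Ent(w_t\nu_0\,\|\,\nu_0)=O(\E\|w_t\|)=o(t). \]
The chain rule gives $J_{t+1}-J_t=\E\,\Ent(g\nu_t\,\|\,\nu_{t+1})$, where $g$ is a single step of the walk. These increments tend to zero along a subsequence. By Pinsker's inequality, and because $1$ is a possible step, $g\nu_t-\nu_t\to0$ in total variation along that subsequence, for each generator $g$. Every $\nu_t$ projects to $m$. Take a weak$^*$ limit point in the dual of $L^1(\Omega,C(\PP(\R^d)))$.
\end{proof}

We recall the algebraic hull of a cocycle \cite[Section~9.2]{Zim}. If a group $E$ acts ergodically on $\Omega$, then every cocycle $\alpha\colon E\times\Omega\to\GL_d(\R)$ is cohomologous to a Zariski dense cocycle $\beta$ with values in some real algebraic group $H$, the \emph{hull} of $\alpha$. Orbits of $H$ in real algebraic varieties are locally closed. Consequently every $\beta$-equivariant map from $\Omega$ to such a variety is constant, and its value is fixed by $H$.

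Let $\mathfrak s$ be the largest quotient of the Lie algebra of $H$ that is semisimple without compact factors. Let $R$ be the kernel of $H\to\Aut(\mathfrak s)$. The minimality argument in the next proof is modelled on \cite{BF}.

\begin{proposition}\label{p:hull}
Suppose that $E$ acts ergodically, that $\alpha$ is bounded, and that $N$ is a finitely generated normal subgroup of $E$ with zero drift. After replacing $\beta$ by a cocycle cohomologous to it in $H$, we have $\beta(N\times\Omega)\subset R$.
\end{proposition}

\begin{proof}
By a \emph{structure} we mean an $N$-equivariant map from $\Omega$ to a countable disjoint union of real algebraic $H$-varieties on which $R$ acts trivially. The product of two structures is a structure, and we can splice countably many structures together along $N$-invariant sets.

The stabiliser in $H/R$ of the value of a structure at $\w$ has a dimension and a finite number of components. This pair is an $N$-invariant function of $\w$, with values in a countable well-ordered set. So there is a structure $\varphi$ for which the pair is minimal almost everywhere. Let $L_\w$ be the stabiliser of $\varphi(\w)$. By considering products, we see that $L_\w$ fixes the value at $\w$ of every structure.

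As $N$ is normal, $E$ permutes the structures. Hence $L_{g\w}$ is the conjugate of $L_\w$ by $\beta(g,\w)$, for all $g\in E$. The Lie algebra of $L_\w$ is therefore constant, equal to an $H$-invariant ideal $\mathfrak l$ of $\mathfrak s$.

Suppose that $\mathfrak l\ne0$. The bundle $\Omega\times\mathfrak l$ is an invariant subquotient of $\Omega\times\End(\R^d)$. For the norm that it inherits in the original trivialisation, its cocycle is bounded and $N$ has zero drift. Lemma~\ref{l:ledrappier} provides an $N$-equivariant family of measures $\nu_\w$ on $\PP(\mathfrak l)$.

Among the nonzero subspaces of least dimension that have positive $\nu_\w$-measure, finitely many have maximal measure. On each of these, $W$ say, the restricted measure gives no mass to proper subspaces. It therefore determines a conformal class of inner products on $W$, its barycentre. This finite set of subspaces with conformal classes is a structure, so it is fixed by $L_\w$. Now the identity component of $L_\w$ is semisimple without compact factors, and it acts on $W$ by similarities. Hence it acts trivially on $W$. This is impossible, since $\mathfrak l$ has trivial centre.

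Thus $L_\w$ is finite. Finite subsets of $\End(\mathfrak s)$ of a given size are parametrised by points of a variety, so $L_\w$ is constant and normal in $H/R<\Aut(\mathfrak s)$. It then commutes with all inner automorphisms of $\mathfrak s$, and so is trivial.

Finally, since orbits are locally closed, there is an $H/R$-equivariant Borel map to $H/R$ from the set of points with trivial stabiliser. Compose it with $\varphi$ and lift to a map $t\colon\Omega\to H$. The cocycle $t(g\w)^{-1}\beta(g,\w)t(\w)$ has the required property.
\end{proof}

We say that a subgroup of $E$ is \emph{rigid in $E$} if it has a fixed point (equivalently, bounded orbits) in every affine isometric action of $E$ on a Hilbert space. If $E$ has property (T), then all of its subgroups are rigid in $E$.

\begin{corollary}\label{c:flag}
In the setting of Proposition~\ref{p:hull}, let $N'<N$ be rigid in $E$. Then $\Omega\times\R^d$ has an $E$-invariant flag of subbundles whose successive quotients carry $N'$-invariant inner products.
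\end{corollary}

\begin{proof}
Take a composition series for the action of $H$ on $\R^d$. The image of $R$ acting on the sum of the composition factors is reductive, and its semisimple part is compact. So it has the form $K\ltimes Z$, where $K$ is compact and $Z$ is the identity component of a split torus that is normalised by $H$. Let $\mathcal W$ be the finite set of weight spaces of $Z$ in the composition factors. It is permuted by $H$.

Choose $K$-invariant inner products on the composition factors for which the weight spaces are orthogonal. Each element of $R$ maps weight spaces to weight spaces by similarities. Returning to the original trivialisation, we obtain an $E$-invariant flag, an $E$-invariant family $(W_\w)_{W\in\mathcal W}$ of subspaces decomposing its quotients, and an $N$-invariant family of conformal classes on these subspaces.

The standard inner product induces a volume on each $W_\w$. The logarithm of the distortion of these volumes is a bounded real cocycle for the action of $E$ on $\Omega\times\mathcal W$. It defines an affine isometric action of $E$ on $L^2(\Omega\times\mathcal W)$. A fixed point for $N'$ gives an $N'$-invariant family of volumes. Normalise the conformal classes by these volumes, and take orthogonal sums.
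\end{proof}

\begin{corollary}\label{c:exponents}
Let $\alpha$ be a bounded cocycle for a group $E$, whose action need not be ergodic. Let $N$ be a finitely generated normal subgroup that has zero drift and is rigid in $E$. If $g,g'\in E$ have the same image in $E/N$, then they have the same Lyapunov exponents almost everywhere.
\end{corollary}

\begin{proof}
We may pass to an ergodic component and apply Corollary~\ref{c:flag} with $N'=N$. The exponents of $\alpha$ are those of the cocycles on the successive quotients of the flag. Let $h$ be the $N$-invariant inner product on one of these quotients. A measurable change of inner product alters $\frac1k\log s_i(\alpha(g^k,\cdot))$ by a quantity that tends to zero in measure, so we may use $h$ to compute the exponents. With respect to $h$, the singular values of $\alpha(g^k,\w)$ are determined by $h(\w)$ and $(g^{-k}h)(\w)$. But $g'^{-k}\in g^{-k}N$, so $g'^{-k}h=g^{-k}h$.
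\end{proof}

\section{Energy on punctured spheres}\label{s:energy}

In this section $G$ is any group equipped with a bounded cocycle. Let $F$ be a free group of finite rank at least $3$, and let $j\colon F\to G$ be a homomorphism with the following property.
\begin{itemize}
\item[$(*)$] For each $\psi\in\Aut(F)$ there is $g\in G$ such that $g\,j(w)g^{-1}=j(\psi(w))$ for all $w\in F$.
\end{itemize}
We let $F$ act on $\Omega$ and on $X$ through $j$. Fix two elements $a,b$ of a basis of $F$. For $\xi\in X$ put
\[ Q(\xi)=\sum_{c\in\{a,b,ab\}}\ \sum_{k\ge1}\frac{d(\xi,c^k\xi)^2}{k^2}. \]
If $Q$ is finite at one point then it is finite everywhere, and $\sqrt Q$ is Lipschitz. So its infimum is the same as its infimum over bounded maps $\Omega\to P$.

\begin{theorem}\label{t:local-global}
If $\inf Q=0$, then $j(F)$ has almost fixed points in $X$.
\end{theorem}

\subsection{The energy of a surface}

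Let $S$ be the Riemann sphere with $k+1$ punctures, where $2\le k\le{\rm rank}(F)$. A \emph{marking} is an isomorphism from $\pi_1(S)$ to a free factor of $F$. Given a marking, we say that a map $u\colon\widetilde S\times\Omega\to P$ is \emph{admissible} if the following hold.
\begin{itemize}
\item It is smooth in the first variable.
\item Over each compact subset of $\widetilde S$, its values and each of its derivatives are bounded, uniformly in $\w$.
\item The associated map $\widetilde S\to X$, also denoted $u$, is $\pi_1(S)$-equivariant.
\end{itemize}
The function $\int_\Omega|du|^2\,dm$ descends to $S$, and we define
\[ \En(u)=\int_S\int_\Omega|du|^2,\qquad e(S)=\inf\{\En(u):u\text{ admissible}\}. \]
Any two markings differ by an automorphism of $F$. By $(*)$, some element of $G$ carries the admissible maps for one marking to those for the other, and preserves energy. Thus \emph{$e(S)$ depends only on the Riemann surface $S$}. Under a $K$-quasiconformal diffeomorphism, energy changes by a factor of at most $K$.

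In a cusp of $S$ we use a conformal coordinate $x+iy$, with $y\ge1$, in which the peripheral element acts by $x\mapsto x+1$.

\begin{lemma}\label{l:pants}
If $\inf Q=0$ and $S$ has three punctures, then $e(S)=0$.
\end{lemma}

\begin{proof}
Choose the marking so that the peripheral elements are $a$, $b$ and $(ab)^{-1}$. Take a smooth, locally finite, equivariant partition of unity $(t_g)_{g\in\pi_1(S)}$ on $\widetilde S$. We arrange that, high in the horoball preserved by a peripheral element $c$, the only nonzero terms are
\[ t_{c^l}=\frac{\psi((x-l)/y)}{\sum_{l'}\psi((x-l')/y)}\qquad(l\in\Z), \]
where $\psi\geq0$ is a bump function supported in $(-2,2)$ and positive on $[-1,1]$. Given a bounded $\xi\in X$, let $u$ be the barycentre of the points $g\xi$ with weights $t_g$. This map is admissible.

By Lemma~\ref{l:bary},
\[ |du|\le\sum_g|dt_g|\,d(u,g\xi)\le\sum_{g,h}|dt_g|\,t_h\,d(g\xi,h\xi). \]
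So the energy over a compact part of $S$ is $O(Q(\xi))$. In the horoball, $t_{c^l}=O(1/y)$ and $|dt_{c^l}|=O(1/y^2)$, and both vanish unless $|x-l|\le2y$. Hence
\[ \int_\Omega|du|^2=O\Big(y^{-3}\sum_{1\le l\le4y}d(\xi,c^l\xi)^2\Big). \]
Integrating over $y$ gives $\En(u)=O(Q(\xi))$, with a constant independent of $\xi$.
\end{proof}

We shall join maps together inside cusps by means of two estimates. First, suppose that $u$ has finite energy. Integrating along vertical lines from a large height, and using the Cauchy--Schwarz inequality, we see that
\begin{equation}\label{e:growth}
\int_{-1}^1d(u(x,y),\xi_0)^2\,dx=o(y)\qquad\text{as }y\to\infty.
\end{equation}
Second, let $u$ and $v$ be equivariant maps defined over a cylinder of circumference $1$ and height $Y$. Interpolate from $u$ to $v$ using barycentres, with weights whose derivative is $O(1/Y)$. By Lemma~\ref{l:bary}, the energy of the interpolation is at most
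\begin{equation}\label{e:glue}
2\En(u)+2\En(v)+O\Big(Y^{-2}\iint d(u,v)^2\,dx\,dy\Big),
\end{equation}
where all terms are computed on the cylinder.

Apply this on the cylinders $Y\le y\le2Y$, with $Y$ large. We find that if $u$ and $v$ are admissible maps of finite energy on $S$, then $u$ can be altered so as to agree with $v$ outside a compact subset of $S$, at an arbitrarily small cost in energy.

\subsection{Moving a puncture}

Let $S^0$ be a sphere with $k$ punctures, where $3\le k\le{\rm rank}(F)$. For $\tau\in S^0$, put $S_\tau=S^0\smallsetminus\{\tau\}$.

\begin{lemma}\label{l:collide}
Suppose that $\inf Q=0$ and $e(S^0)=0$. Then $e(S_\tau)\to0$ as $\tau$ tends to any puncture of $S^0$.
\end{lemma}

\begin{proof}
Choose a coordinate $z$ in which the puncture is $0$, and write $\tau=e^{2\pi i(s+iM)}$, with $s\in[0,1]$ and $M\to\infty$. The surface $S_\tau$ is the union of an outer piece $\{|z|>|\tau|^{2/3}\}$ and an inner piece $\{|z|<|\tau|^{1/3}\}$. The outer piece lies in $S^0$, and $z\mapsto z/\tau$ maps the inner piece into $S'=\C\smallsetminus\{0,1\}$. These two maps are homotopy equivalences, and both pieces carry free factors of $\pi_1(S_\tau)$. So a marking of $S_\tau$, transported continuously in $(s,M)$, gives fixed markings of $S^0$ and $S'$.

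By hypothesis and Lemma~\ref{l:pants}, there are admissible maps $u$ on $S^0$ and $v$ on $S'$ of energy less than any given $\varepsilon$. Use $u$ on the outer piece and $v$ on the inner piece, and interpolate on their intersection. This intersection is a cylinder of height $M/3$ that lies at depth between $M/3$ and $2M/3$ in a cusp of each surface. By \eqref{e:growth} and \eqref{e:glue}, the energy of the interpolation tends to zero as $M\to\infty$, uniformly in $s$. Thus $\limsup e(S_\tau)\le2\varepsilon$.
\end{proof}

\begin{proposition}\label{p:subharmonic}
If $\tau\mapsto e(S_\tau)$ is finite at some point of $S^0$, then it is finite, continuous and subharmonic on $S^0$.
\end{proposition}

\begin{proof}
Fix $\tau_0\in S^0$ and a coordinate $z$ near it. Let $\chi$ be a bump function that equals $1$ near $\tau_0$ and is supported in a small disc in $S^0$. For $\tau$ in a sufficiently small closed disc $D$ centred at $\tau_0$, the map
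\[ f_\tau(z)=z+(\tau-\tau_0)\chi(z) \]
is a diffeomorphism from $S=S_{\tau_0}$ to $S_\tau$. It is conformal outside a fixed compact set, and its dilatation tends to $1$ as $\tau\to\tau_0$. This gives finiteness and continuity. We use $f_\tau$ to identify the admissible maps on $S_\tau$ with those on $S$, and we write $\En_\tau$ for the energy on $S_\tau$. It remains to prove that $e(S_{\tau_0})$ is at most the mean of $e(S_\tau)$ over $\partial D$.

\smallskip\noindent\emph{Step 1: boundary values.}
Let $\varepsilon>0$. By compactness and continuity, there are admissible maps $u_1,\dots,u_p$ such that the open sets
\[ \{\theta\in\partial D:\En_\theta(u_i)<e(S_\theta)+\varepsilon\} \]
cover $\partial D$. By the remark after \eqref{e:glue}, we may assume that all the $u_i$ agree with $u_1$ outside a compact subset of $S$. Take barycentres with respect to a partition of unity subordinate to this cover. Lemma~\ref{l:bary} shows that we obtain a smooth family $(u_\theta)_{\theta\in\partial D}$ of admissible maps with $\En_\theta(u_\theta)\le e(S_\theta)+\varepsilon$.

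\smallskip\noindent\emph{Step 2: extension along discs.}
For each $(z,\w)\in\widetilde S\times\Omega$, let $U(z,\cdot,\w)\colon D\to P$ be the harmonic map with boundary values $\theta\mapsto u_\theta(z,\w)$. As $P$ is a Hadamard manifold, this map exists, is unique, and is smooth up to the boundary \cite{Ham}. Nonpositive curvature also makes the Dirichlet problem for the Jacobi operator uniquely solvable. So, by the implicit function theorem in H\"older spaces, the harmonic map depends smoothly on its boundary values.

When $z$ ranges over a compact set, the boundary values and each of their $z$-derivatives range over bounded subsets of $C^\infty$, and such subsets are precompact. Hence $U$ is smooth in $(z,\tau)$, with bounds on compact sets that are uniform in $\w$. By uniqueness, each $U_\tau=U(\cdot,\tau,\cdot)$ is equivariant, and it agrees with $u_1$ outside a fixed compact subset of $S$. Thus $U_\tau$ is admissible and $\tau\mapsto\En_\tau(U_\tau)$ is continuous on $D$.

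\smallskip\noindent\emph{Step 3: the Siu--Sampson formula.}
The map $(z,\tau)\mapsto(f_\tau(z),\tau)$ identifies $S\times D$ with the complex surface $\mathcal S=\{(z,\tau):z\in S_\tau,\ \tau\in D\}$. Since $f_\tau(z)$ is holomorphic in $\tau$, the discs $\{z\}\times D$ become holomorphic discs in $\mathcal S$.

Fix $\w$, and choose holomorphic coordinates $z_1,z_2$ on $\mathcal S$. Write $U_a=\partial U/\partial z_a$ and $U_{\bar b}=\partial U/\partial\bar z_b$, and put $B_{a\bar b}=\nabla_aU_{\bar b}=\nabla_{\bar b}U_a$. Extend the metric of $P$ complex bilinearly, and consider the form
\[ \eta=i\sum\eta_{a\bar b}\,dz_a\wedge d\bar z_b,\qquad\eta_{a\bar b}=\langle U_a,U_{\bar b}\rangle. \]
We have
\begin{align*}
\partial_{\bar1}\eta_{2\bar2}-\partial_{\bar2}\eta_{2\bar1}&=\langle B_{2\bar1},U_{\bar2}\rangle-\langle B_{2\bar2},U_{\bar1}\rangle,\\
\partial_{\bar2}\eta_{1\bar1}-\partial_{\bar1}\eta_{1\bar2}&=\langle B_{1\bar2},U_{\bar1}\rangle-\langle B_{1\bar1},U_{\bar2}\rangle.
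\end{align*}
Apply $\partial_1$ to the first line and $\partial_2$ to the second, and add. This shows that the coefficient of $(i\,dz_1\wedge d\bar z_1)\wedge(i\,dz_2\wedge d\bar z_2)$ in $i\partial\bar\partial\eta$ is
\[ 2|B_{1\bar2}|^2-2\langle B_{1\bar1},B_{2\bar2}\rangle+2\langle\mathsf R(U_1,U_2)U_{\bar1},U_{\bar2}\rangle. \]
The last term equals $2|[U_1,U_2]|^2$. At any given point, we can choose coordinates in which the disc $\{z\}\times D$ through that point is the $z_2$-axis. Since $U$ is harmonic on this disc, $B_{2\bar2}=0$ there. Hence $i\partial\bar\partial\eta\ge0$ everywhere.

\smallskip\noindent\emph{Step 4: integration over the fibres.}
Average $\eta$ over $\Omega$. The result is a smooth form on $\mathcal S$, which we still call $\eta$, with $i\partial\bar\partial\eta\ge0$ and $2\int_{S_\tau}\eta=\En_\tau(U_\tau)$.

Near each puncture, $\eta$ is the pullback of a $2$-form by a holomorphic coordinate function on the cusp (this is $z-\tau$ at the moving puncture). Multiply these $2$-forms by cutoff functions of the same coordinates, and add their pullbacks. We obtain a closed $(1,1)$-form $\eta_\infty$ with constant fibre integrals, such that $\eta-\eta_\infty$ has compact support in the fibre direction. If $\kappa\ge0$ is a test function on the interior of $D$, then Stokes' theorem gives
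\[ \int_D\Big(\int_{S_\tau}\eta\Big)\,i\partial\bar\partial\kappa=\int_{\mathcal S}(\eta-\eta_\infty)\wedge i\partial\bar\partial\kappa=\int_{\mathcal S}\kappa\;i\partial\bar\partial\eta\ \ge\ 0. \]
So $\En_\tau(U_\tau)$ is subharmonic, and
\[ e(S_{\tau_0})\le\En_{\tau_0}(U_{\tau_0})\le\mathop{\rm mean}_{\theta\in\partial D}\En_\theta(u_\theta)\le\mathop{\rm mean}_{\theta\in\partial D}e(S_\theta)+\varepsilon.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local-global}]
We show by induction on the number of punctures that $e(S)=0$ for every $S$ with at most ${\rm rank}(F)+1$ punctures. Lemma~\ref{l:pants} is the base case. If $e(S^0)=0$, then $\tau\mapsto e(S_\tau)$ is nonnegative and subharmonic, and it tends to zero at every puncture of $S^0$. By the maximum principle, it vanishes identically.

Now take $S$ with $\pi_1(S)=F$, and a small disc $B\subset\widetilde S$. For each element $x$ of a basis of $F$, choose an isotopy of embeddings $B\to\widetilde S$ from the inclusion to its translate by $x$. Integrating $|du|$ along the tracks of this isotopy gives
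\[ \int_Bd(u(z),xu(z))^2=O(\En(u)), \]
with a constant independent of $u$. As $\En(u)$ can be made arbitrarily small, $j(F)$ has almost fixed points.
\end{proof}

\section{Completing the proofs of Theorems A, B and C}\label{s:main}

Let $G=\Aut(F_n)$, with $n\ge66$. Given a decomposition $F_n=V*\langle y\rangle$, let $R_y(V)$ be the group of automorphisms that fix $V$ pointwise and send $y$ to $yw$ for some $w\in V$. Define $L_y(V)$ in the same way, using left multiplication. We regard the automorphism group of a free factor as a subgroup of $G$, acting trivially on a chosen complement.

\begin{theorem}\label{t:almost}
For every bounded cocycle for $G$, each of the groups $\Inn(F_n)$, $R_y(V)$ and $L_y(V)$ has almost fixed points in $X$.
\end{theorem}

\begin{proof}
The groups $L_y(V)$ and $R_y(V)$ are conjugate, so we need only consider the natural isomorphisms $j\colon F_n\to\Inn(F_n)$ and $j\colon V\to R_y(V)$. Both satisfy $(*)$. By Theorem~\ref{t:local-global}, it suffices to prove that $\inf Q=0$.

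Proposition~\ref{p:cyclic} and \eqref{e:conj} give $\|j(a^k)\|=O(k^\theta)$ with $\theta<1/2$. The same holds for $b$ and $ab$, by $(*)$. Hence $Q(\xi_0)<\infty$.

Let $A$ be a free factor of the domain of $j$ with a basis of six elements $a,b,c,\dots$, and let $E=\langle j(A),\Aut(A)\rangle$. Then $j(A)$ is normal in $E$, and it has zero drift by Proposition~\ref{p:drift}. We claim that $N'=j(\langle a,b\rangle)$ is rigid in $E$. For $w\in\langle a,b\rangle$, let $\phi_w\in\Aut(A)$ send $c$ to $cw$ and fix the other basis elements. Then
\[ j(w)=j(c)^{-1}\phi_w\,j(c)\,\phi_w^{-1}. \]
The group $\Aut(A)$ has property (T) \cite{KKN}, so it has bounded orbits in any affine isometric action of $E$ on a Hilbert space. The displayed formula shows that $N'$ does too.

Suppose first that $E$ acts ergodically. We apply Corollary~\ref{c:flag}. After an orthogonal change of frames, $\alpha|_E$ is block upper triangular, and its block diagonal part $\bar\alpha$ has a block diagonal $N'$-invariant inner product $h\colon\Omega\to P$. Let $\bar Q$ be defined like $Q$, but using $\bar\alpha$.

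Let $\sigma_s$ be the diagonal matrix that equals $e^{-ls}$ on the $l$th block, so that $\sigma_s^{-1}\alpha\sigma_s\to\bar\alpha$ as $s\to\infty$. If $\xi$ is bounded and block diagonal, then $s\mapsto\sigma_s\xi(\w)$ is a geodesic. So for $g\in E$ the function
\[ s\longmapsto d\big(\sigma_s\xi(g\w),\,\alpha(g,\w)\sigma_s\xi(\w)\big) \]
is convex. It converges to $d(\xi(g\w),\bar\alpha(g,\w)\xi(\w))$, and is therefore nonincreasing. By monotone convergence, $Q(\sigma_s\xi)$ decreases to $\bar Q(\xi)$. In particular $\bar Q(\xi_0)<\infty$ and $\inf Q\le\bar Q(\xi)$.

Let $\xi_D(\w)$ be the point reached by moving from $o$ towards $h(\w)$ for a distance $D$, or until $h(\w)$ is reached. The map $\xi_D$ is bounded and block diagonal. In a CAT(0) space, moving towards a fixed point in this way is $1$-Lipschitz. Since $h$ is invariant, the integrand of $\bar Q(\xi_D)$ is therefore dominated by that of $\bar Q(\xi_0)$. It also tends to zero pointwise as $D\to\infty$. Thus $\bar Q(\xi_D)\to0$, and $\inf Q=0$.

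In general, $Q$ is the integral of the corresponding functions $Q_\epsilon$ on the ergodic components $\epsilon$ of $E$. The argument above gives $\inf Q_\epsilon=0$ for almost every $\epsilon$. Choose a sequence $\xi_0,\xi^1,\xi^2,\dots$ of simple maps $\Omega\to P$ that is $L^2$-dense for every probability measure on $\Omega$. On each component, use whichever of the first $k$ terms minimises $Q_\epsilon$. This defines a point of $X$, at which $Q$ tends to zero as $k\to\infty$, by dominated convergence.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{t:A}, \ref{t:B} and \ref{t:C}]
Given a bounded cocycle for $\G$, apply Theorem~\ref{t:almost} to the induced cocycle for $G$. It follows that the finitely generated group $N=\G\cap\Inn(F_n)$ has almost fixed points, and hence zero drift. It is rigid in $\G$, because $\G$ has property (T) \cite{KKN}.

Theorem~\ref{t:A} now follows from Corollary~\ref{c:flag}, on choosing frames that are adapted to the flag and orthonormal on its quotients.

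In Theorem~\ref{t:B}, the hull is $H$ and the subgroup $R$ is trivial. So Proposition~\ref{p:hull} gives a cohomologous cocycle $\beta$ that is trivial on $N\times\Omega$. If $g\in\G$ and $\nu\in N$, then $g\nu=\nu'g$ for some $\nu'\in N$, and the cocycle identity gives $\beta(g,\nu\w)=\beta(g\nu,\w)=\beta(g,\w)$. Thus $\beta$ descends to $\G/N$ and to the space of $N$-ergodic components.

In Theorem~\ref{t:C}, the derivative cocycle is bounded when expressed in a measurable orthonormal framing. The first assertion is therefore a case of Corollary~\ref{c:exponents}. The assertions about entropy follow from Ruelle's inequality and Pesin's formula \cite{BP}, which respectively bound and express $h_m$ as the integral of the sum of the positive exponents.
\end{proof}

\section{Polynomially growing automorphisms}\label{s:poly}

To prove Theorem~\ref{t:D}, we apply Corollary~\ref{c:exponents} to groups of transvections. For this we need to know that they are rigid in their normalisers.

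We use the following quantitative form of property (T), due to Kaluba, Kielak and Nowak \cite{KKN}. Let $\Sigma_k\subset\SAut(F_k)$ consist of the $4k(k-1)$ left and right Nielsen transformations of a basis and their inverses. There is a constant $c>0$ such that, for $k\ge7$, every vector $v$ in an orthogonal representation of $\SAut(F_k)$ satisfies
\begin{equation}\label{e:gap}
\sum_{s\in\Sigma_k}|sv-v|^2\ge ck\,|v-v'|^2,
\end{equation}
where $v'$ is the projection of $v$ to the invariant vectors.

\begin{lemma}\label{l:hol}
If $k$ is sufficiently large, then $F_k$ is rigid in $F_k\rtimes\SAut(F_k)$.
\end{lemma}

\begin{proof}
Consider an affine isometric action on a Hilbert space. The set $\mathcal F$ of points fixed by $\SAut(F_k)$ is nonempty, closed and affine. For $p\in\mathcal F$, the number $\delta(p)=|xp-p|$ is the same for all primitive elements $x$.

For an unordered basis $Y$ of $F_k$, let $m_Y$ be the mean of the points $yp$ with $y\in Y$. Then $\phi m_Y=m_{\phi(Y)}$ for $\phi\in\SAut(F_k)$. This group is transitive on unordered bases, so all the $m_Y$ have the same projection $p'$ to $\mathcal F$. Note that $|p'-p|\le\delta(p)$.

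A Nielsen transformation of $Y$ replaces a single element $y$ by an element $y'$ with $y^{-1}y'$ primitive. It therefore moves $m_Y$ by $\delta(p)/k$. By \eqref{e:gap},
\[ |m_Y-p'|\le2\delta(p)/\sqrt{ck}\qquad\text{for every }Y. \]
Now let $Y=\{x,y_2,\dots,y_k\}$ and $Y'=\{x^{-1},x^{-1}y_2,\dots,x^{-1}y_k\}$. Then $|xm_{Y'}-m_Y|=\delta(p)/k$, and so
\[ \delta(p')\le\Big(\frac4{\sqrt{ck}}+\frac1k\Big)\delta(p). \]
For large $k$ this is at most $\delta(p)/2$. Iterating, we obtain a Cauchy sequence in $\mathcal F$ whose limit is fixed by $F_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:D}]
Take $n\ge66$ so large that Lemma~\ref{l:hol} applies with $k=n-1$.

\smallskip\noindent$(1)\Rightarrow(2)$.
Fix a bounded cocycle. For $F_n=V*\langle y\rangle$, put
\[ E_y=(L_y(V)\times R_y(V))\rtimes\Aut(V). \]
The normal subgroups $L_y(V)$ and $R_y(V)$ have zero drift by Theorem~\ref{t:almost}, and they are rigid in $E_y$ by Lemma~\ref{l:hol}. Corollary~\ref{c:exponents} now shows the following.
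\begin{itemize}
\item[$(\dagger)$] The exponents of an element of $E_y$ depend only on its image in $\Aut(V)$, and the exponents of an element of $G$ depend only on its outer class.
\end{itemize}

Let $F_n=B*\langle y_1,\dots,y_r\rangle$, with $r\ge0$. We prove by induction on the rank of $B$ that if $\phi\in\Aut(B)$ has polynomially growing outer class, then its exponents vanish. We are free to replace $\phi$ by a power. In particular the case of rank one is trivial.

We are also free to change $\phi$ by an inner automorphism of $B$. Indeed, conjugation of $B$ by $w\in B$ is the product of $\ad_w$ with the commuting automorphisms $y_i\mapsto w^{-1}y_iw$. We can remove these factors one at a time using $(\dagger)$, since $\phi$ and the remaining factors lie in $E_{y_i}$ at each stage.

By the Kolchin theorem of Bestvina, Feighn and Handel \cite{BFH}, a power of the outer class of $\phi$ fixes a free splitting of $B$ with one orbit of edges. Passing to a further power and to a representative that fixes an oriented edge, we arrive at one of two cases.

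In the first case, $B=B_1*B_2$ is a nontrivial decomposition and $\phi$ preserves each factor. Then $\phi=\phi_1\phi_2$, where the $\phi_i\in\Aut(B_i)$ commute and have polynomially growing outer classes. By induction, $\|\phi^k\|\le\|\phi_1^k\|+\|\phi_2^k\|=o(k)$.

In the second case, $B=B'*\langle x\rangle$, where $\phi(B')=B'$ and $\phi(x)\in xB'$. Then $\phi\in E_x$. By $(\dagger)$ it has the same exponents as $\phi|_{B'}\in\Aut(B')$, and these vanish by induction.

\smallskip\noindent$(2)\Rightarrow(3)$.
This is Ruelle's inequality.

\smallskip\noindent$(3)\Rightarrow(1)$.
Suppose that the outer class of $\phi$ grows exponentially. Hanany \cite[Theorem~1.4]{Han2}, extending theorems of Hadari \cite{Had} and Liu \cite{Liu}, proved that there is then a finite-index subgroup of $F_n$, preserved by a representative of this class, on whose first homology that representative has an eigenvalue off the unit circle. By transfer, we may take this subgroup $K$ to be characteristic. The group $\Aut(F_n)$ acts on the torus $\Hom(K,\R/\Z)$ by automorphisms, and the representative has positive entropy for Haar measure. By Theorem~\ref{t:C}, so does $\phi$.
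\end{proof}

\end{document}
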